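\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,enumerate}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\LIM}{LIM}

\begin{document}

\title[Menger sponges and Poincar\'e inequalities]{Quasisymmetric images of Menger sponges\\ and Poincar\'e inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no Ahlfors regular space quasisymmetric to the Menger sponge supports a $(1,2)$-Poincar\'e inequality, and that the Menger sponges of base at least six are not quasisymmetric to any Loewner space.
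\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d)$ be a complete metric space with a Borel measure $\mu$. The space is Ahlfors $Q$-regular if
\[C^{-1}r^Q\le\mu(B(x,r))\le Cr^Q\]
whenever $x\in X$ and $0<r<\diam X$. It supports a $(1,p)$-Poincar\'e inequality if there are $C,A\ge1$ such that
\[
\frac1{\mu(B)}\int_B|u-u_B|\,d\mu\le Cr\left(\frac1{\mu(AB)}\int_{AB}g^p\,d\mu\right)^{1/p}
\]
for every ball $B$ of radius $r$, every locally integrable $u$ and every upper gradient $g$ of $u$. Here $u_B$ is the mean of $u$ over $B$. The inequality gets stronger as $p$ decreases. By a \emph{Loewner space} we mean an Ahlfors $Q$-regular space, $Q>1$, with a $(1,Q)$-Poincar\'e inequality. These are the spaces to which Heinonen and Koskela \cite{HK} extended the theory of quasiconformal maps.

A homeomorphism $f\colon(X,d)\to(X',d')$ is $\eta$-quasisymmetric, for a homeomorphism $\eta$ of $[0,\infty)$, if
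\[
\frac{d'(f(x),f(y))}{d'(f(x),f(z))}\le\eta\left(\frac{d(x,y)}{d(x,z)}\right)
\]
for all distinct $x,y,z\in X$. The Ahlfors regular conformal dimension of $X$ is the infimum of those $Q$ for which $X$ is quasisymmetric to an Ahlfors $Q$-regular space. By a theorem of Tyson \cite{Ty}, a Loewner space realizes this infimum. A basic uniformization problem is to decide which fractals are quasisymmetric to Loewner spaces.

Fix an integer $b\ge3$. Divide $[0,1]^3$ into $b^3$ congruent closed cubes, keep the ones that meet an edge of $[0,1]^3$, and repeat the operation in each cube that was kept. We call the limit set $M_b$ the \emph{Menger sponge of base $b$}. The usual Menger sponge is $M_3$. Each $M_b$ is homeomorphic to many Loewner spaces, for instance to the boundaries of the hyperbolic buildings of Bourdon and Pajot \cite{BP} and to the spaces of Laakso \cite{La}. These examples even support a $(1,1)$-Poincar\'e inequality. Bourdon and Kleiner \cite{BK} proved that $M_3$ has the combinatorial Loewner property, and Kleiner \cite[Conjecture 7.5]{Kl} had conjectured that self-similar spaces with this property are quasisymmetric to Loewner spaces. One of the model cases of his conjecture is therefore the following; compare \cite[Question 8.3]{Kl}.

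\begin{question}\label{q:main}
Is $M_b$ quasisymmetric to a Loewner space?
\end{question}

For a combinatorially Loewner space such as $M_3$, this is the same as asking whether the conformal dimension is attained \cite[Section 1.6]{CE}. Anttila and Eriksson-Bique \cite{AE1} disproved Kleiner's conjecture by means of iterated graph systems, on which the extremal functions can be computed explicitly; see also \cite{AER}. Cartesian powers of the Sierpi\'nski carpet were recently shown not to attain their conformal dimension \cite{AE2}. Neither argument applies to $M_b$ itself. In another direction, Murugan and Shimizu \cite{MS} proved that an optimal measure on the carpet has to be comparable to an energy measure, and Murugan \cite{Mu} has extended results of this type to generalized Sierpi\'nski carpets, a class containing the sponges. These results do not exclude any Poincar\'e inequality, and to our knowledge even the $(1,1)$-inequality had not been excluded for any $b$.

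The purpose of this paper is to prove the next theorem, which is done in Section \ref{sec:proof}.

\begin{theorem}\label{thm:main}
Let $b\ge3$ and let $X$ be an Ahlfors $Q$-regular space quasisymmetric to $M_b$. Then $X$ does not support a $(1,\min\{2,Q\})$-Poincar\'e inequality.
\end{theorem}

Our argument loosely resembles the way in which Garc\'ia-Bravo, Rajala and Zhu \cite{GRZ} handle an unknown change of metric on a planar domain. They replace functions by the cuts bounding their level sets, complete these cuts through the holes, and use only properties of the holes that survive the change of metric. Our cuts are the level sets of a single harmonic function, and all of them satisfy a perimeter bound. The Jordan curves of \cite{GRZ} are not available in $\R^3$. We work with the plane sections of a piece of the sponge that is surrounded by holes on all four sides. We move such a section until it touches a level set. A reflection argument then forces the level set to approximate a whole face of a small copy of $M_b$, and a face is too large for the perimeter bound.

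Let us see what Theorem \ref{thm:main} gives for Question \ref{q:main}. We need the following elementary bound, which is also proved in Section \ref{sec:proof}.

\begin{lemma}\label{lem:dim}
Suppose that $M_b$ is quasisymmetric to an Ahlfors $Q$-regular Loewner space. Then $Q<8/3$ if $b=3$, $Q<7/3$ if $b\in\{4,5\}$, and $Q<2$ if $b\ge6$.
\end{lemma}

For $b\ge6$ the exponent in Theorem \ref{thm:main} is thus $Q$ itself, and the question is answered completely.

\begin{corollary}\label{cor:loewner}
If $b\ge6$, then $M_b$ is not quasisymmetric to a Loewner space.
\end{corollary}

The sponge $M_3$ contains the product of an interval and two middle-thirds Cantor sets. Hence its conformal dimension is at least $1+\log4/\log3>2$, see \cite{MT}, and Theorem \ref{thm:main} takes the following form.

\begin{corollary}\label{cor:standard}
No Ahlfors regular space quasisymmetric to $M_3$ supports a $(1,2)$-Poincar\'e inequality. In particular, $M_3$ is not quasisymmetric to a Laakso space or to the boundary of a Bourdon--Pajot building.
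\end{corollary}

We emphasize that for $b\in\{3,4,5\}$ our result falls short of a full answer to Question \ref{q:main}. It leaves open the possibility of a Loewner metric with $Q>2$ for which the $(1,2)$-Poincar\'e inequality fails. The exponent $2$ is used only once, in Lemma \ref{lem:comparison}, to obtain a strong comparison principle for $Q$-harmonic functions. We do not know how to avoid it there. In general, the Poincar\'e exponent cannot be lowered by passing to tangent spaces \cite{Sc}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $b\ge3$ and write $M=M_b$. A \emph{cell} of level $n$ is the copy of $M$ in one of the cubes of side $b^{-n}$ kept at the $n$th step. Its \emph{faces} are its intersections with the faces of that cube. They are copies of the connected planar carpet $S_b$ defined by $M\cap\{x_1=0\}=\{0\}\times S_b$. The set $M$ is path connected, contains the edges of $[0,1]^3$, is invariant under the symmetries of $[0,1]^3$, and satisfies
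\begin{equation}\label{eq:proj}
M\subset[0,1]\times S_b.
\end{equation}
We write $\alpha\asymp\beta$ if $C^{-1}\alpha\le\beta\le C\alpha$.

Let $d$ be a metric on $M$ quasisymmetric to the Euclidean one, and let $\varrho(x,s)$ be the $d$-diameter of $\{y\in M:|y-x|<s\}$. Since $M$ is connected, quasisymmetry has the following consequences, which we use without further comment.
\begin{itemize}
\item We have $d(x,y)\asymp\varrho(x,|x-y|)$, and $B(x,c\varrho(x,s))\subset\{y:|y-x|<s\}$.
\item If $s\asymp s'$ and $|x-y|\le Cs$, then $\varrho(x,s)\asymp\varrho(y,s')$.
\item There is a bounded function $\kappa$ on $(0,1]$, tending to $0$ at $0$, with $\varrho(x,ts)\le\kappa(t)\varrho(x,s)$.
\item A cell of side $s$ containing $x$, and each of its faces, has $d$-diameter comparable to $\varrho(x,s)$. The interior of its cube contains a $d$-ball of comparable radius.
\end{itemize}
In particular, faces are porous, so they are null sets for every Ahlfors regular measure on $(M,d)$.

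We will need to know that the faces stay large in every such metric. The first bound below holds because $S_b$ contains the product of an interval and a Cantor set \cite{MT}. The second is due to Kwapisz \cite{Kw}. Recall that for $S_b$ the conformal Assouad dimension equals the Ahlfors regular conformal dimension \cite{MT}.

\begin{theorem}\label{thm:face}
Every metric space quasisymmetric to $S_b$ has Assouad dimension at least $1+\log2/\log b$. If $b=3$, its Assouad dimension is at least $1.7$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:dim}]
Let $(M,d,\mu)$ be the Loewner structure. Put $n_0=n_{b-1}=4b-4$ and $n_i=4$ for $0<i<b-1$. Then $n_i$ is the number of cells of level one in the slab $i/b\le x_1\le(i+1)/b$. Let $s>0$ solve $\sum_in_i^{-s}=1$ and put $t_i=n_i^{-s}$. If $K$ is a cell of level $k$ whose slab has the digits $i_1,\dots,i_k$, set $t(K)=t_{i_1}\cdots t_{i_k}$, and let $B_K$ be a ball of radius $2\diam_dK$ centered in $K$. Define
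\[
g_k=\sum_K\frac{t(K)}{\diam_dK}\,\chi_{B_K},
\]
where the sum is over the cells of level $k$.

A curve joining the faces $x_1=0$ and $x_1=1$ meets a cell $K$ in each slab, and for large $k$ it also leaves $B_K$. Hence the integral of $g_k$ along it is at least $1$. The cells contain pairwise disjoint balls comparable to the $B_K$, so Bojarski's lemma \cite[Exercise 2.10]{He} gives
\[
\int g_k^Q\,d\mu\le C\sum_Kt(K)^Q=C\Big(\sum_it_i^{\,Q-1/s}\Big)^k.
\]
In a Loewner space this curve family has positive $Q$-modulus \cite{HK}. Therefore $Q\le1+1/s$. Finally, $2(4b-4)^{-\sigma}+(b-2)4^{-\sigma}>1$ holds for $\sigma=3/5$ if $b=3$, for $\sigma=3/4$ if $b\in\{4,5\}$, and for $\sigma=1$ if $b\ge6$. In each case $s>\sigma$, and the claim follows.
\end{proof}

Next we recall the analytic tools. We write $N^{1,Q}$ for the Newtonian Sobolev space and $g_u$ for the minimal $Q$-weak upper gradient of $u$. For these notions, and for the Sobolev and Rellich--Kondrachov theorems, we refer to \cite{HaK,HKSTbook}. Parts (1) and (2) below are from \cite{Ch}, see also \cite{FHK,Ke}. Part (3) is from \cite{KS}, combined with \cite{KZ}.

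\begin{theorem}\label{thm:PI}
Let $X$ be a complete Ahlfors $Q$-regular space supporting a $(1,p)$-Poincar\'e inequality, where $1<p\le Q$.
\begin{enumerate}
\item The space $N^{1,Q}(X)$ is reflexive and Lipschitz functions are dense in it. There is a local linear operator $D$ from $N^{1,Q}_{\rm loc}$ to $\R^N$-valued functions that obeys the product and chain rules and satisfies $|Du|\asymp g_u$ almost everywhere.
\item Pointed measured Gromov--Hausdorff limits of the spaces $(X,d/r_k,r_k^{-Q}\mu,x_k)$, $r_k\to0$, are Ahlfors $Q$-regular and support a $(1,p)$-Poincar\'e inequality.
\item Quasiminimizers of $\int g_u^Q\,d\mu$ in an open set have continuous representatives. If such a function is nonnegative in $B(x,r)$, then $\sup_{B(x,r/C)}u\le Cu(x)$.
\end{enumerate}
\end{theorem}

The next result is the quasisymmetric invariance of the $Q$-energy \cite[Sections 8 and 9]{HKST}.

\begin{theorem}\label{thm:QS}
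Let $f\colon W\to W'$ be an $\eta$-quasisymmetric homeomorphism between open subsets of two Ahlfors $Q$-regular Loewner spaces. Then $f$ and $f^{-1}$ preserve null sets. If $J_f$ is the volume derivative of $f$ and $u\in N^{1,Q}_{\rm loc}(W')$, then $u\circ f\in N^{1,Q}_{\rm loc}(W)$ and
\[
g_{u\circ f}^Q\asymp J_f\,(g_u\circ f)^Q\quad\text{almost everywhere}.
\]
The constants depend only on $\eta$ and on the data of the two spaces.
\end{theorem}

From now on we assume that Theorem \ref{thm:main} is false. Thus $(M,d,\mu)$ is Ahlfors $Q$-regular, $d$ is quasisymmetric to the Euclidean metric, and a $(1,p)$-Poincar\'e inequality holds with
\[p=\min\{2,Q\}.\]
By Theorem \ref{thm:face} we have $Q>1$, so the space is Loewner. Comparing Lemma \ref{lem:dim} with Theorem \ref{thm:face}, we see that $Q<3$ and that
\begin{equation}\label{eq:fat}
\text{every space quasisymmetric to $S_b$ has Assouad dimension greater than $Q-1$.}
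\end{equation}

The metric $d$ need not have any symmetries, so our first task is to find an energy that has all of them. The averaging below is in the spirit of the invariant conformal structures of Sullivan and Tukia \cite{Tu} and of the self-similar energies in \cite{MS}. A \emph{local similarity} is a bijection $\gamma\colon W\to W'$ between open subsets of $M$ of the form $\gamma(x)=b^{-j}Ox+e$, where $j\in\Z$, $O$ is a signed permutation matrix and $e\in\Z[1/b]^3$. Local similarities are uniformly quasisymmetric with respect to $d$.

\begin{lemma}\label{lem:form}
There is a local symmetric bilinear map that assigns to $u,v\in N^{1,Q}_{\rm loc}(W)$, with $W\subset M$ open, a measurable function $\langle\nabla u,\nabla v\rangle$ on $W$, and has the following properties. It obeys the product and chain rules in each variable, $|\nabla u|:=\langle\nabla u,\nabla u\rangle^{1/2}\asymp g_u$, and for every local similarity $\gamma$,
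\begin{equation}\label{eq:inv}
\langle\nabla(u\circ\gamma),\nabla(v\circ\gamma)\rangle=J_\gamma^{2/Q}\,\langle\nabla u,\nabla v\rangle\circ\gamma\quad\text{almost everywhere}.
\end{equation}
\end{lemma}

\begin{proof}
Almost every $x\in W$ lies in the interior of the cube of a cell of level $n$, for every $n$. Put
\[
\Gamma_n(u,v)(x)=\sum_F\big(J_F^{-2/Q}\,D(u\circ F)\cdot D(v\circ F)\big)(F^{-1}(x)),
\]
where $F$ runs over the $48$ similarities of $[0,1]^3$ onto that cube. By Theorem \ref{thm:QS}, $\Gamma_n(u,u)\asymp g_u^2$ uniformly in $n$.

A local similarity $\gamma$ maps every small cell in its domain onto a cell. Indeed, the image is a copy of $M$ in a grid cube, and this cube was kept because its interior meets $M$. Since $J_{\gamma\circ F}=(J_\gamma\circ F)J_F$, for almost every $x$ and all large $n$ we get
\begin{equation}\label{eq:shift}
\Gamma_n(u\circ\gamma,v\circ\gamma)(x)=J_\gamma(x)^{2/Q}\,\Gamma_{n+j}(u,v)(\gamma(x)).
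\end{equation}

Fix a Banach limit $\mathrm{Lim}$. If $f_n$ are measurable and $f^*=\sup_n|f_n|$ is finite almost everywhere, then by $L^1$--$L^\infty$ duality there is a unique function $\LIM f_n$, bounded by $f^*$ in absolute value, with
\[
\int\psi\,\LIM f_n\,d\mu=\mathrm{Lim}\int\psi f_n\,d\mu\quad\text{whenever }\psi f^*\in L^1(\mu).
\]
This operation is monotone, shift invariant and linear over measurable functions. It annihilates sequences that tend to zero almost everywhere, and it commutes with changes of variable that preserve null sets. Hence $\langle\nabla u,\nabla v\rangle=\LIM\Gamma_n(u,v)$ has the required properties, and \eqref{eq:inv} follows from \eqref{eq:shift}.
\end{proof}

The Gram matrix of finitely many functions is positive semidefinite almost everywhere, so in pointwise computations we may treat their gradients as Euclidean vectors. For $\cA(\xi)=|\xi|^{Q-2}\xi$ we have the standard inequalities
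\begin{equation}\label{eq:mono}
\begin{split}
\langle\cA(\xi)-\cA(\zeta),\xi-\zeta\rangle&\ge c\,(|\xi|+|\zeta|)^{Q-2}|\xi-\zeta|^2,\\
|\cA(\xi)-\cA(\zeta)|&\le C(|\xi|+|\zeta|)^{Q-2}|\xi-\zeta|.
\end{split}
\end{equation}
We call $u\in N^{1,Q}_{\rm loc}(W)$ \emph{harmonic} in a relatively open set $W\subset M$ if
\[
\int\langle\cA(\nabla u),\nabla\varphi\rangle\,d\mu=0
\]
for all $\varphi\in N^{1,Q}$ with compact support in $W$. It is enough to test with Lipschitz functions. Harmonic functions are quasiminimizers, and we always take their continuous representatives. By \eqref{eq:inv}, the measures $|\nabla u|^Q\mu$ and $\langle\cA(\nabla u),\nabla\varphi\rangle\mu$ are preserved by local similarities, and so is harmonicity.

The following criterion will let us glue functions along faces.

\begin{lemma}\label{lem:glue}
Let $u$ be continuous in an open set $W\subset M$. Suppose that for each compact $W'\subset W$ the sums $\sum_K(\osc_Ku)^Q$, taken over the cells of level $n$ that meet $W'$, stay bounded as $n\to\infty$. Then $u\in N^{1,Q}_{\rm loc}(W)$.
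\end{lemma}

\begin{proof}
Take a partition of unity $\{\psi_K\}$ indexed by the cells of level $n$, where $\psi_K$ is supported within Euclidean distance $b^{-n}/2$ of $K$ and is $C(\diam_dK)^{-1}$-Lipschitz. Pick $x_K\in K$ and set $u_n=\sum u(x_K)\psi_K$. Then $u_n\to u$ locally uniformly. If the support of $\psi_{K'}$ meets $K$, the cubes of $K$ and $K'$ have a common vertex, and this vertex belongs to both cells. Therefore
\[
\int_Kg_{u_n}^Q\,d\mu\le C\sum_{K'\cap K\ne\emptyset}(\osc_{K'}u)^Q.
\]
So $(u_n)$ is locally bounded in $N^{1,Q}$, and the claim follows by reflexivity.
\end{proof}

Since $(\diam_dK)^Q\le C\mu(K)$, Lipschitz functions satisfy the hypothesis of the lemma.

We now change the metric so that the measure becomes the energy measure of a harmonic function. For Dirichlet forms this reduction is due to Kajino and Murugan \cite{KM}. It is also close to Cheeger's construction of generalized linear functions \cite{Ch}. We perform the blow-up along cells that are surrounded by holes. Put
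\[U=M\cap\{0<x_1<1\}.\]
Note that the sections $U\cap\{x_1=t\}$ are compact.

\begin{lemma}\label{lem:blowup}
There are a metric $\theta$ on $M$ quasisymmetric to the Euclidean one, a complete Ahlfors $Q$-regular space $(Y,\theta,\nu)$ that supports a $(1,p)$-Poincar\'e inequality and contains $(U,\theta)$ as an open subset, and a harmonic function $h$ in $U$ such that $|\nabla h|^Q\mu=\nu$ on $U$.
\end{lemma}

\begin{proof}
Let $f$ minimize $\int|\nabla f|^Qd\mu$ among the functions in $N^{1,Q}(M)$ that equal $0$ where $x_1\le1/3$ and $1$ where $x_1\ge2/3$. Then $f$ is harmonic in $M\cap\{1/3<x_1<2/3\}$, and its energy there is positive by the Poincar\'e inequality. Choose in this set a Lebesgue point $x_0$ of $|\nabla f|^Q$ at which the value is positive. After multiplying $f$ by a constant, the value is $1$.

The set
\[
K^*=b^{-1}(1,0,0)+b^{-2}(1,b-1,b-1)+b^{-2}M
\]
is a cell contained in $(0,1)^3$. It is disjoint from the other cells of level two in its slab, because the second and third coordinates of those cells range over intervals whose two digits belong to $\{0,b-1\}$. For large $k$, take a cell of level $k$ containing $x_0$, and let $F_k$ be the homothety of $M$ onto the subcell that corresponds to $K^*$. Then $F_k(U)$ is open in $M$, so $F_k|_U$ is a local similarity. Put
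\[
r_k=\diam_dF_k(M),\qquad\theta_k(x,y)=\frac{d(F_k(x),F_k(y))}{r_k},\qquad\nu_k(E)=\frac{\mu(F_k(E))}{r_k^Q}.
\]

The metrics $\theta_k$ have diameter one and are uniformly quasisymmetric to the Euclidean metric. Along a subsequence they converge uniformly to a metric $\theta$ with the same property, and the spaces $(M,d/r_k,r_k^{-Q}\mu,F_k(0))$ converge to a space $(Y,\theta,\nu)$ containing $(M,\theta)$ isometrically. For each $x\in U$ the $d$-distance from $F_k(x)$ to $M\setminus F_k(M)$ is at least $c(x)r_k$, with $c(x)>0$ independent of $k$. Hence $U$ is open in $Y$ and $\nu_k\to\nu$ weakly in $U$. The properties of $Y$ follow from Theorem \ref{thm:PI}(2).

The functions $h_k=r_k^{-1}f\circ F_k-c_k$ are harmonic in $U$ for any constants $c_k$. Since $F_k(M)\subset B(x_0,Cr_k)$, the choice of $x_0$ and \eqref{eq:inv} show that the total variation of $|\nabla h_k|^Q\mu-\nu_k$ in $U$ tends to zero. In particular, the energies of the $h_k$ are bounded. As $U$ is connected, we can choose the $c_k$ and a further subsequence so that $h_k\to h$ in $L^Q_{\rm loc}(U,\mu)$. Let $\psi\ge0$ be Lipschitz with compact support in $U$. Testing the equations of $h_k$ and $h_m$ with $\psi(h_k-h_m)$ gives
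\[
\int\psi\,\langle\cA(\nabla h_k)-\cA(\nabla h_m),\nabla h_k-\nabla h_m\rangle\,d\mu\le C_\psi\|h_k-h_m\|_{L^Q(\operatorname{spt}\psi)}\longrightarrow0.
\]
By \eqref{eq:mono}, together with H\"older's inequality if $Q<2$, we get $h_k\to h$ in $N^{1,Q}_{\rm loc}(U)$. Thus $h$ is harmonic and $|\nabla h|^Q\mu=\nu$ on $U$.
\end{proof}

By Theorem \ref{thm:QS}, applied to the identity map of $U$, the measures $\mu$ and $\nu$ have the same null sets in $U$, and the two metrics define the same local Sobolev space there. We multiply $\langle\nabla u,\nabla v\rangle$ by $(d\mu/d\nu)^{2/Q}$ and integrate against $\nu$ from now on. This changes neither the measures associated with the energy nor the class of harmonic functions. Balls, diameters, upper gradients and the function $\varrho$ will refer to $\theta$. With these conventions,
\[
|\nabla u|\asymp g_u\qquad\text{and}\qquad|\nabla h|=1\quad\text{almost everywhere in }U.
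\]

Part (2) of the next lemma is the perimeter bound for the level sets of $h$.

\begin{lemma}\label{lem:h}
For each compact $U'\subset U$ there are $c,C,r_0>0$ such that the following hold for $x\in U'$ and $0<r<r_0$.
\begin{enumerate}
\item The function $h$ is $C$-Lipschitz in $B(x,r)$.
\item $\nu(\{y\in B(x,r):|h(y)-h(x)|<t\})\le Ctr^{Q-1}$ for all $t>0$.
\item There is $y\in B(x,r)$ with $h(y)\ge h(x)+cr$.
\item If $E\subset U'$ is a face of a cell and $\diam E<r_0$, then $\osc_Eh\ge c\diam E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $g_h\le C$ and the Poincar\'e inequality.

For (2), let $\psi$ be a $C/r$-Lipschitz cutoff function that equals $1$ on $B(x,r)$ and is supported in $B(x,2r)$. Let $h_t$ be the truncation of $h-h(x)$ at the levels $\pm t$. Testing with $\psi h_t$ yields
\[
\int_{\{|h-h(x)|<t\}}\psi\,d\nu\le t\int|\nabla\psi|\,d\nu\le Ctr^{Q-1}.
\]

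By (2) and Ahlfors regularity, $\osc_{B(x,r)}h\ge cr$ for all small $r$. Let $H=\sup_{B(x,r)}h$. Theorem \ref{thm:PI}(3), applied to $H-h$, gives $\osc_{B(x,r/C)}h\le C(H-h(x))$, and (3) follows.

If (4) fails for all $c$ and $r_0$, there are faces $E_j\subset U'$ with diameters $D_j\to0$ and $\osc_{E_j}h\le\varepsilon_jD_j$, where $\varepsilon_j\to0$. Let $x\in E_j$ and $\varepsilon_jD_j<t\le r\le D_j$, and consider a $t$-separated subset of $E_j\cap B(x,r)$. The balls of radius $t/2$ around its points are disjoint, and by (1) they lie in $B(x,2r)\cap\{|h-h(x)|<Ct\}$. By (2), the subset has at most $C(r/t)^{Q-1}$ points. Now transfer the metrics $\theta/D_j$ from $E_j$ to $S_b$ by similarities. A subsequence converges uniformly to a metric on $S_b$ that is quasisymmetric to the Euclidean one and has Assouad dimension at most $Q-1$. This contradicts \eqref{eq:fat}.
\end{proof}

The last ingredient is a quantitative comparison principle. Its proof combines Moser's logarithmic estimate with De Giorgi's iteration. The coefficients may be unbounded, as in the work of Trudinger \cite{Tr}. Let $A$ be the dilation constant in the Poincar\'e inequality of $Y$.

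\begin{lemma}\label{lem:comparison}
Let $B=B(y,r)$ satisfy $4AB\subset U$, and let $h_1,h_2$ be harmonic in $4AB$ with $u=h_1-h_2>0$. Suppose that for some $\Lambda\ge1$,
\[
|\nabla h_1|\ge\Lambda^{-1}\ \text{almost everywhere},\qquad\int_{4AB}(|\nabla h_1|+|\nabla h_2|)^Q\,d\nu\le\Lambda r^Q.
\]
Then, with $C$ depending only on $\Lambda$ and the data,
\[
r^{-Q}\int_{2B}|\log u-(\log u)_B|\,d\nu\le C\qquad\text{and}\qquad(\log u)_B\le\log u(y)+C.
\]
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. Put $w=-\log u$, $G=|\nabla h_1|+|\nabla h_2|$ and $q=\max\{2,Q\}<3$. Let $\psi\ge0$ be Lipschitz with compact support in $4AB$, and let $\Phi\ge0$ be smooth, bounded and nondecreasing. Test the equations of $h_1$ and $h_2$ with $\psi^2\Phi(w)/u$ and subtract. Since
\[
\nabla\big(\psi^2\Phi(w)/u\big)=2\psi\,\Phi(w)\,\frac{\nabla\psi}u-\psi^2\big(\Phi(w)+\Phi'(w)\big)\frac{\nabla u}{u^2},
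\]
the inequalities \eqref{eq:mono} and the Cauchy--Schwarz inequality give
\[
\int\psi^2\Phi(w)\,G^{Q-2}|\nabla w|^2\,d\nu\le C\int\Phi(w)\,G^{Q-2}|\nabla\psi|^2\,d\nu.
\]
Let $\Phi$ increase to the characteristic function of $(k,\infty)$, where $k\in[-\infty,\infty)$, and write $Z=\{w>k\}\cap\operatorname{spt}\psi$. We claim that
\begin{equation}\label{eq:log}
\big\|\psi|\nabla w|\big\|_{L^p(Z)}\le C\,\big\||\nabla\psi|\big\|_\infty\,\nu(Z)^{1/q}.
\end{equation}
If $Q\ge2$, this follows from $G^{Q-2}\ge\Lambda^{2-Q}$ and from H\"older's inequality in the form $\int_ZG^{Q-2}d\nu\le C\nu(Z)^{2/Q}$. If $Q<2$, it follows from $G^{Q-2}\le\Lambda^{2-Q}$ and
\[
\int_Z\psi^Q|\nabla w|^Q\,d\nu\le\Big(\int_Z\psi^2G^{Q-2}|\nabla w|^2\,d\nu\Big)^{Q/2}\Big(\int_{4AB}G^Q\,d\nu\Big)^{1-Q/2}.
\]
Taking $k=-\infty$ and $\psi=1$ on $2AB$, and applying the $(1,p)$-Poincar\'e inequality, we obtain the first assertion.

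For the second one, fix $k\in\R$ and put
\[
r_j=\tfrac12+2^{-j-1},\qquad k_j=k+1-2^{-j},\qquad\alpha_j=\nu\big(\{w>k_j\}\cap B(y,r_j)\big).
\]
Let $\psi_j$ be a $C2^j$-Lipschitz cutoff function that equals $1$ on $B(y,r_{j+1})$ and is supported in $B(y,r_j)$. Set $\varphi_j=\psi_j\min\{(w-k_j)_+,1\}$. Either $p=Q$, or $p=2$ and $2Q/(Q-2)>4$. In both cases the Sobolev inequality with exponent $4$ is available, and with \eqref{eq:log} it gives
\[
2^{-j-1}\alpha_{j+1}^{1/4}\le\|\varphi_j\|_{L^4}\le C\big\||\nabla\varphi_j|\big\|_{L^p}\le C2^j\alpha_j^{1/q}.
\]
Hence $\alpha_{j+1}\le C\,256^j\alpha_j^{4/3}$, and $\alpha_j\to0$ provided that $\alpha_0$ is smaller than a fixed constant. By the first assertion and Chebyshev's inequality, this is so for $k=w_B+C$ with $C$ large. As $w$ is continuous, we conclude that $w(y)\le w_B+C+1$.
\end{proof}

We can now derive the contradiction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
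We first find a section that touches a level set of $h$. For $0<t<1$ let $H(t)$ be the maximum of $h$ on $M\cap\{x_1=t\}$. By Lemma \ref{lem:h}(3), $h$ has no local maximum in $U$. Since the sets $M\cap\{t'\le x_1\le t''\}$ are compact, it follows that
\[
H(t)<\max\{H(t'),H(t'')\}\qquad\text{for }0<t'<t<t''<1.
\]
Thus $H$ is increasing on $[1/2,1)$ if $H(1/3)\le H(1/2)$, and it is decreasing on $(0,1/3]$ otherwise. Transporting $\theta$, $\nu$ and $h$ by the symmetry $x_1\mapsto1-x_1$ if necessary, we may assume that $H$ is increasing on $[2/3,1)$.

Choose integers $n,j$ so that $\ell=b^{-n}$ and $a=(jb+1)\ell$ satisfy $2/3\le a-\ell$ and $a+\ell<1$. Let $P=\{x_1=a\}$, let $z\in M\cap P$ satisfy $h(z)=H(a)$, and normalize $h(z)=0$. Then
\begin{equation}\label{eq:onesided}
h\le0\quad\text{on }M\cap\{a-\ell\le x_1\le a\}.
\end{equation}
We use Lemma \ref{lem:h} with $U'=M\cap\{|x_1-a|\le\ell\}$.

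Next we fold the left side of $P$ onto the right side. Folding maps of this kind go back to the work of Barlow and Bass on carpets, see \cite{BB}. Let $I\subset\R$ be the union of the intervals $[i\ell,(i+1)\ell]$ with $i\equiv0$ or $i\equiv b-1$ modulo $b$. The two slabs of width $\ell$ adjacent to $P$ lie in the same slab of level $n-1$. Inside a kept cube of level $n-1$, a cube of the right slab is kept if both of its transversal intervals lie in $I$. A cube of the left slab is kept if at least one of them does. By Lemma \ref{lem:h}(3) and \eqref{eq:onesided}, $z$ is a limit of points of $M$ with $x_1>a$. Hence $z_2,z_3\in I$.

Let $R$ be a small open Euclidean cube centered at $z$, and put
\[W^\pm=M\cap R\cap\{\pm(x_1-a)>0\}.\]
Let $\sigma$ be the reflection in $P$, and let $\tau_i$ be the reflection in $\{x_i=z_i\}$. Let $\mathcal G$ consist of $\sigma$ and of the maps $\sigma\tau_i$ for those $i\in\{2,3\}$ with $z_i\in\partial I$. By the description above,
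\[
W^-=\bigcup_{\gamma\in\mathcal G}\gamma(W^+),
\]
and these sets overlap only in faces. Define $\Pi=\gamma^{-1}$ on $\gamma(W^+)$. In coordinates, $\Pi$ replaces $x_1$ by $2a-x_1$, and for $i=2,3$ it replaces $x_i$ by $2z_i-x_i$ if $x_i\notin I$. So $\Pi$ is well defined and $1$-Lipschitz in the Euclidean metric, and it extends to the closure of $W^-$. Set
\[
v=-h\qquad\text{and}\qquad\phi=h\circ\Pi\qquad\text{on }\overline{W^-}.
\]

The function $\phi$ is harmonic in $W^-$. To see this, note that $\Pi$ maps small cells onto cells and is at most three-to-one. By Lemma \ref{lem:h}(1), $(\osc_Kh)^Q\le C\nu(K)$ for small cells $K$ near $z$. Hence $\phi\in N^{1,Q}_{\rm loc}(W^-)$ by Lemma \ref{lem:glue}. Similarly, if $\varphi$ is Lipschitz with compact support in $W^-$, then $\widetilde\varphi=\sum_{\gamma\in\mathcal G}\varphi\circ\gamma$ is a Sobolev function with compact support in $W^+$. Faces are null sets, and in the interiors of small cells the maps $\gamma$ are local similarities. Therefore
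\[
\int_{W^-}\langle\cA(\nabla\phi),\nabla\varphi\rangle\,d\nu=\int_{W^+}\langle\cA(\nabla h),\nabla\widetilde\varphi\rangle\,d\nu=0.
\]
In the same way, for open sets $V\subset W^-$,
\begin{equation}\label{eq:energyphi}
\int_V|\nabla\phi|^Q\,d\nu\le3\,\nu(\Pi(V)).
\end{equation}

Let us compare $\phi$ with $v$. For $x\in W^-$ near $z$, put $t=a-x_1$ and $\delta=|x-\Pi(x)|/2\ge t$. The number $\delta$ is the Euclidean distance from $x$ to $[a,\infty)\times I\times I$. Hence $h\le0$ at all points of $M$ that are closer than $\delta$ to $x$, and Lemma \ref{lem:h}(3) gives
\begin{equation}\label{eq:lower}
v(x)\ge c\,\varrho(x,\delta).
\end{equation}
By \eqref{eq:proj}, the orthogonal projection of $\Pi(x)$ to $P$ belongs to $M$, and $h\le0$ there. So Lemma \ref{lem:h}(1) gives
\begin{equation}\label{eq:upper}
\phi(x)\le C\varrho(\Pi(x),t)\le C\kappa(t/\delta)\,\varrho(x,\delta).
\end{equation}
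Consequently,
\[
\lambda:=\limsup_{W^-\ni x\to z}\frac{\phi(x)}{v(x)}<\infty.
\]
Moreover, $\lambda>0$. Indeed, for every small $r$ there is $y\in B(z,r)$ with $h(y)\ge cr$, and $y\in W^+$ by \eqref{eq:onesided}. The point $x=\sigma(y)$ satisfies $|x-z|=|y-z|$, so $\theta(x,z)\le Cr$. Thus $\phi(x)\ge cr$ and $v(x)\le Cr$.

Let $m\ge1$ be an integer and let $0<\varepsilon<\lambda/2$. In the rest of the proof, $C$ and $c$ do not depend on $m$, $\varepsilon$ or $x$, while $C_m$ and $c_m$ may depend on $m$. The function
\[u=(\lambda+\varepsilon)v-\phi\]
is positive at all points of $W^-$ that are close enough to $z$. There are also points $x\in W^-$ arbitrarily close to $z$ with $\phi(x)>(\lambda-\varepsilon)v(x)$. Fix such a point, so close to $z$ that all the sets considered below lie in the neighbourhood where $u>0$ on $W^-$. By \eqref{eq:lower} and \eqref{eq:upper} we have $\kappa(t/\delta)\ge c$, and hence $t\asymp\delta$.

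Let $K$ be a smallest cell that contains $x$ and has a face $E$ in $P$, and let $s$ be its side. Then $s/b\le t\le s$. Write $D=\varrho(x,s)$, so that $D\asymp\diam E$. Using \eqref{eq:upper} once more,
\begin{equation}\label{eq:small}
u(x)\le2\varepsilon v(x)\le C\varepsilon\phi(x)\le C\varepsilon D.
\end{equation}
Note also that $\Pi(K)$ lies within Euclidean distance $Cs$ of $x$.

We propagate \eqref{eq:small} towards $E$. Consider
\[
T=\{y\in K:a-y_1\ge sb^{-m}\}\qquad\text{and}\qquad E_m=E-(sb^{-m},0,0).
\]
The set $E_m$ is the union of the far faces of the subcells of side $sb^{-m}$ adjacent to $E$. By \eqref{eq:proj}, it is the whole section of $K$ by its plane. A path in $K$ from a point of $T$ to $E$ stays in $T$ until it meets $E_m$. Since $E_m$ is connected, so is $T$. Also $x\in T$.

Choose $r=c_mD$ so small that, for every $y\in T$, the ball $B(y,4Ar)$ lies within Euclidean distance $sb^{-m}/2$ of $y$. These balls are contained in $W^-$. By \eqref{eq:energyphi}, the integral of $|\nabla\phi|^Q$ over any of them is at most $CD^Q\le C_mr^Q$. Thus Lemma \ref{lem:comparison} applies to $h_1=(\lambda+\varepsilon)v$ and $h_2=\phi$ on each $B(y,r)$, with $\Lambda\le C_m$. Since $T$ is connected and $\diam T\le CD$, every $y\in T$ is joined to $x$ by a chain of at most $C_m$ points of $T$ with consecutive distances less than $r$. We apply the first assertion of Lemma \ref{lem:comparison} along the chain and the second one at $x$, and obtain
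\[
(\log u)_{B(y,r)}\le\log u(x)+C_m\qquad\text{for all }y\in T.
\]
By \eqref{eq:small}, each of these balls contains a point at which $u\le C_m\varepsilon D$.

Finally, let $w\in E$. Using the ball centered at the corresponding point of $E_m$, we find $y'$ with $|y'-w|\le2sb^{-m}$ and $u(y')\le C_m\varepsilon D$. We also have $|\Pi(y')-\Pi(w)|\le2sb^{-m}$. Hence Lemma \ref{lem:h}(1) gives $|u(w)-u(y')|\le C\kappa(2b^{-m})D$. By \eqref{eq:onesided}, $v(w)\ge0$ and $\phi(w)\le0$. Therefore
\[
0\le-\lambda h(w)\le u(w)\le\big(C_m\varepsilon+C\kappa(2b^{-m})\big)D\qquad\text{for every }w\in E.
\]
Choosing first $m$ large and then $\varepsilon$ small, we obtain arbitrarily small faces $E\subset U'$ for which $\osc_Eh/\diam E$ is as small as we wish. This contradicts Lemma \ref{lem:h}(4) and proves the theorem.
\end{proof}

\end{document}
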